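\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{A converse to Pansu's lower bound for conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Cd}{\dim_{\mathrm{C}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\ch}{\operatorname{ch}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
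\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
Pansu showed that a well-spread random curve in a metric space $X$ gives a lower bound for the conformal (Hausdorff) dimension $\Cd X$. We prove a converse for every compact doubling space. Once curves are replaced by \emph{threads}, which look like curves at most scales, Pansu's method gives the exact value of $\Cd X$. In particular, we characterise the compact doubling spaces of conformal dimension zero. We deduce that
\begin{displaymath} \Cd (X \times Y) \geq \Cd X + \Cd Y \end{displaymath}
for all compact doubling spaces, and that every uniformly perfect minimal space in this class contains a minimal set of dimension one. We also determine which Borel subsets of $[0,1]$ have dimension one under all quasisymmetric homeomorphisms of the line.
\end{abstract}

\maketitle

\section{Introduction}

Two definitions are needed to state the problem.

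\begin{definition}[Quasisymmetric maps] Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f \colon (X,d) \to (Y,d')$ is \emph{$\eta$-quasisymmetric} if $d(x,y) \leq t\,d(x,z)$ always implies $d'(f(x),f(y)) \leq \eta(t)\,d'(f(x),f(z))$. It is \emph{quasisymmetric} if this holds for some $\eta$.
\end{definition}

\begin{definition}[Conformal dimension] The number $\Cd X$ is the infimum of the Hausdorff dimensions of the quasisymmetric images of $X$. If it equals $\Hd X$, then $X$ is \emph{minimal}.
\end{definition}

A lower bound for $\Cd X$ has to withstand all quasisymmetric maps at once. Most known bounds descend from the following criterion of Pansu \cite{Pa}, see also \cite[Section 4.1]{MT}.

\begin{thm}[Pansu]\label{pansu} Let $X$ be a compact uniformly perfect space with a doubling measure $\mu$, and let $s > 1$. Assume that $\gamma$ is a random curve in $X$, with diameter bounded from below, such that
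\begin{displaymath} \Prob\{\gamma \cap B \neq \emptyset\}^{s/(s - 1)} \lesssim \mu(B) \end{displaymath}
for all balls $B$. Then $\Cd X \geq s$.
\end{thm}

Does every lower bound for conformal dimension have a reason of this kind? Curves alone are not enough, because Bishop and Tyson \cite{BT} found totally disconnected minimal sets of every dimension at least one. Hakobyan \cite{Ha} and Binder, Hakobyan and Li \cite{BHL} extended the criterion from curves to Cantor sets of conformal dimension one, and the latter authors used this to prove that the Brownian graph is minimal. These results give sufficient conditions.

For the variant of $\Cd$ defined with Assouad dimension, converses are known. Keith and Laakso \cite{KL} proved one in terms of curves in weak tangents. Carrasco Piaggio \cite{C} and Murugan \cite{Mu} identified the conformal Assouad dimension with the critical exponent of a combinatorial modulus. Eriksson-Bique \cite{EB} showed that the same exponent gives $\Cd X$ for a class of connected quasiself-similar spaces. In general it does not: a countable compact set can have a cube as a weak tangent.

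Nor can lower bounds be certified by a measure on $X$, as they are in Frostman's lemma. Tukia \cite{Tu} mapped a subset of $[0,1]$ of full length to a set of arbitrarily small dimension. Bate and Orponen \cite{BO} did the same for Hausdorff measure on certain minimal sets $[0,1] \times E$, Romney \cite{R} for Lebesgue measure on cubes, and Qiu and Wang \cite{QW} for every locally finite Borel measure on a doubling space. Kovalev \cite{Ko} proved that $\Cd X \notin (0,1)$, but we know of no earlier geometric condition equivalent to $\Cd X = 0$, even for compact subsets of $\R$.

This paper proves the converse to Theorem \ref{pansu} for all compact doubling spaces. We first describe the objects that replace curves.

\begin{definition}[Nets and crossings]\label{nets} Let $(X,d)$ be compact and \emph{doubling}: for some $N \geq 2$, no ball of radius $10r$ contains more than $N$ points with mutual distances at least $r$. Rescale so that $\diam X < 1$, and put $L := 16N$.

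For $0 < \delta \leq 1/(100L)$ and $k \geq 0$, write $r_{k} := \delta^{k}$. Fix a set $V_{k} \subset X$ whose points have mutual distances at least $r_{k}$, such that the closed balls $B(v,r_{k})$, $v \in V_{k}$, cover $X$. The elements of the disjoint union $V$ of the sets $V_{k}$ are called \emph{vertices}. The \emph{children} of $v \in V_{k}$ are the elements of
\begin{displaymath} \ch(v) := V_{k + 1} \cap B(v,3r_{k}). \end{displaymath}
A \emph{crossing} of $v$ is a set $\gamma \subset V_{k + 1} \cap B(v,2r_{k})$ with $\diam \gamma \geq r_{k}/L$, any two points of which can be joined inside $\gamma$ by steps of length at most $6r_{k + 1}$.
\end{definition}

\begin{definition}[Threads] A \emph{thread} $T$ is obtained as follows. Start from a vertex $v_{0}$, the \emph{root}. For every vertex $v$ reached so far, choose a set of successors $S(v)$ which is either a crossing of $v$ or a single child of $v$. In the second case, the step from $v$ is a \emph{jump}. We also write $T$ for the set of all vertices reached. A \emph{branch} is a sequence $v_{0},v_{1},\ldots$ with $v_{j + 1} \in S(v_{j})$.

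We call $T$ an \emph{$\epsilon$-thread} if there is a constant $C$ such that, for all $k$, every branch has at most $\epsilon k + C$ jumps among its first $k$ steps. For $s > 1$, the \emph{$s$-energy} of a random thread $T$ is
\begin{displaymath} \sum_{v \in V} \Prob\{v \in T\}^{s/(s - 1)}. \end{displaymath}
\end{definition}

Recall that $X$ is \emph{uniformly perfect} if there is $c > 0$ such that $\diam B(x,r) \geq cr$ for all $x \in X$ and $0 < r \leq 1$. Our main result is the following. It holds for any choice of the nets.

\begin{thm}\label{main} Let $X$ be compact, doubling and uniformly perfect.
\begin{enumerate}
\item[(i)] If $X$ has an $\epsilon$-thread for every $\delta$ and every $\epsilon > 0$, then $\Cd X \geq 1$. Otherwise $\Cd X = 0$.
\item[(ii)] Let $Q > 1$. Then $\Cd X \geq Q$ if and only if, for every $1 < s < Q$, every $\delta$ and every $\epsilon > 0$, there is a random $\epsilon$-thread of finite $s$-energy.
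\end{enumerate}
\end{thm}

Uniform perfectness can be removed, provided that jumps into small isolated clusters are charged more than other jumps. For $v \in V_{k}$, write
\begin{displaymath} B_{v} := B(v,20r_{k}) \quad \text{and} \quad \tau(v) := \min\{1,\diam(B_{v})/r_{k}\}. \end{displaymath}
A \emph{price} is a non-increasing function $\varphi \colon (0,1] \to [1,\infty)$, extended by $\varphi(0) := \infty$. A jump to $w$ costs $\varphi(\tau(w))$. A thread is a \emph{$\varphi$-thread} if there is a constant $C$ such that, for all $k$, the jumps among the first $k$ steps of any branch cost at most $k + C$ in total.

\begin{thm}\label{mainGeneral} Theorem \ref{main} holds for every compact doubling space, if ``every $\epsilon > 0$'' is replaced by ``every price $\varphi$'', and $\epsilon$-threads are replaced by $\varphi$-threads.
\end{thm}

Theorem \ref{main} follows, because $\tau \geq c$ in a uniformly perfect space. Indeed, a $\varphi$-thread with $\varphi \geq 1/\epsilon$ is an $\epsilon$-thread, and an $\epsilon$-thread with $\epsilon = 1/\varphi(c)$ is a $\varphi$-thread.

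Frostman's lemma is closely tied to the product and subset theorems for Hausdorff dimension. The proof of Theorem \ref{mainGeneral} has two similar consequences. Lower bounds for products were obtained in \cite{BT,Ha} when one factor is an interval or a suitable Cantor set; the next result needs no special factor.

\begin{cor}\label{product} If $X$ and $Y$ are non-empty compact doubling spaces, then
\begin{displaymath} \Cd (X \times Y) \geq \Cd X + \Cd Y. \end{displaymath}
\end{cor}

The spaces in \cite{Ha,BHL} were shown to be minimal by finding one-dimensional minimal sets inside them. Such sets are always present.

\begin{cor}\label{subset} Let $X$ be compact, doubling, uniformly perfect and minimal, with $\Hd X > 1$. Then there is a compact set $F \subset X$ with $\Cd F = \Hd F = 1$.
\end{cor}

For subsets of $\R$, one usually asks about quasisymmetric homeomorphisms of the whole line. Many sufficient conditions for minimality are known here, mostly for Cantor sets of Moran type, see \cite{SW,HW,DWXX}. Our method gives a necessary and sufficient condition for all Borel sets. Call a probability measure on $[0,1)$ \emph{fair} if every dyadic interval either divides its mass equally between its two halves, or gives all of it to one half.

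\begin{thm}\label{line} For a Borel set $E \subset [0,1]$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Hd f(E) = 1$ for every quasisymmetric $f \colon \R \to \R$.
\item[(b)] $\inf_{f} \Hd f(E) > 0$, where $f$ ranges over the same maps.
\item[(c)] For every $0 < t < 1$, there are a fair measure $\mu$ and a constant $C$ such that $\spt \mu \subset E$ and $\mu(I) \leq C|I|^{t}$ for all dyadic intervals $I$.
\end{enumerate}
\end{thm}

The equivalence of (a) and (b) is due to Kovalev \cite{Ko}; the new part is (c). By Tukia's example, the condition $\spt \mu \subset E$ cannot be weakened to $\mu(E) = 1$.

Our arguments leave two questions open.

\begin{question} Is there a version of Theorem \ref{mainGeneral} for compact spaces that are not doubling? \end{question}

\begin{question} In Corollary \ref{subset}, does $X$ contain minimal sets of every dimension between $1$ and $\Hd X$? \end{question}

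\subsection{Notation} Balls are closed, and $\calH^{s}$ is $s$-dimensional Hausdorff measure. For $s > 1$, we write $s' := s/(s - 1)$. A vertex $v \in V_{k}$ has \emph{generation} $k$, and $r(v) := r_{k}$. The only vertex of generation zero is denoted by $o$. If $w \in \ch(v)$, then $v$ is a \emph{parent} of $w$. For $x \in X$, we fix vertices $v_{k}(x) \in V_{k}$ with $d(x,v_{k}(x)) \leq r_{k}$. The family of crossings of $v$ is $\Gamma(v)$. We write $A \lesssim B$ if $A \leq CB$, where $C$ does not depend on the points, vertices or generations involved, and $A \sim B$ if $A \lesssim B \lesssim A$.

\subsection{Outline of the proof} The hard direction is to construct a map when there are too few threads. The starting point is the method of Bate and Orponen \cite{BO}. They prescribe the sizes of image pieces by a Riesz product, taken from \cite{GKS}. Each factor is large on the middle third of an interval, and has the same tiny value on the two outer thirds. The factors are switched on in rapidly growing windows of scales, and distances in the remaining directions are then matched to the product. The tiny value lowers the dimension. Since it is the same at both ends, it affects only the constant of quasisymmetry.

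We let the large part of each factor depend on the space. It must block all crossings, and it should lie where later compression is easiest. A backward recursion, in Section \ref{secPotential}, finds the best position. If the limit of the recursion vanishes, we run the optimal factors in successive windows (Section \ref{secRiesz}) and match a metric to their product (Sections \ref{secMetric} and \ref{secRelation}). This metric has small dimension. If the limit does not vanish, duality turns it into a random thread (Section \ref{secThreads}). The jumps of the thread are dual to the tiny values of the factors. Section \ref{secDistortion} completes the proof of Theorem \ref{mainGeneral}, and Section \ref{secConsequences} contains the other results. The proof of Theorem \ref{line} can be read on its own, and shows the idea in its simplest form.

\subsection{Other sources} Building a metric from admissible weights on nets goes back to \cite{KL,C}, see also \cite{Mu}. Weights on hyperbolic fillings were used for upper bounds on Hausdorff dimension by Miller and Tian \cite{MiT} and in \cite{QW}. Section \ref{secRelation} is a self-contained variant of this technique. The duality in Appendix \ref{A} is known, see \cite{AP}. Determinacy was applied to Hausdorff dimension in \cite{CFJ}, with a different game.

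\section{Constructions}\label{secConstructions}

Fix $X$, $\delta$ and the nets as in Definition \ref{nets}. The following facts are immediate, and will be used without comment.
\begin{itemize}
\item Every vertex other than $o$ has between $1$ and $N$ parents. Every vertex has at most $M = M(N,\delta)$ children. Also, $v_{k + 1}(x) \in \ch(v_{k}(x))$.
\item If $w \in \ch(v)$, then $B_{w} \subset B_{v}$. All descendants of $v$ lie in $B(v,4r(v))$.
\item If $B_{w}$ contains another vertex of the same generation as $w$, then $\tau(w) = 1$. This applies to all members of a crossing.
\end{itemize}

\subsection{Construction of the potential}\label{secPotential} Fix $s > 0$ and a \emph{floor}, that is, a non-decreasing function $\omega \colon [0,1] \to [0,1]$ which vanishes exactly at $0$. A function $\sigma \colon \ch(v) \to [0,1]$ is \emph{admissible} for $v$ if $\sum_{w \in \gamma} \sigma(w) \geq 1$ for all $\gamma \in \Gamma(v)$. For $h \colon V \to [0,1]$, let
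\begin{displaymath} \Mod_{s}(v,h) := \min\Big\{ \sum_{w \in \ch(v)} \sigma(w)^{s}h(w) : \sigma \text{ is admissible for } v \Big\}. \end{displaymath}
Minimisers will always be chosen to vanish outside the union of the crossings. Define
\begin{equation}\label{Phi} \Phi h(v) := (4/L)^{s}\Mod_{s}(v,h) + \sum_{w \in \ch(v)} \omega(\tau(w))h(w). \end{equation}
This is a continuous non-decreasing function of the values of $h$ on $\ch(v)$.

\begin{definition}[Potentials] An \emph{$(s,\omega)$-potential} is a function $h \colon V \to [0,1]$ with $h(o) > 0$ and $h \leq \Phi h$.
\end{definition}

For $n \geq 0$, set $h_{n} := 1$ on all generations $k \geq n$. On the earlier generations, define $h_{n}$ by the backward recursion
\begin{equation}\label{recursion} h_{n}(v) := \min\{1,\Phi h_{n}(v)\}. \end{equation}

\begin{lemma}\label{dichotomy} If there is no $(s,\omega)$-potential, then $h_{n}(v) \to 0$ for every $v \in V$.
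\end{lemma}

\begin{proof} Backward induction gives $h_{n + 1} \leq h_{n}$. The limit $h$ satisfies $h = \min\{1,\Phi h\}$, so $h(o) = 0$ by assumption. Suppose that $h(w) > 0$ for some $w \neq o$. Then $\tau(w) > 0$. Otherwise $B_{w}$ would be a single point, so $\Gamma(w) = \emptyset$ and $\tau = 0$ on $\ch(w)$, which gives $\Phi h(w) = 0$. The second term in \eqref{Phi} now shows that $h(v) > 0$ for every parent $v$ of $w$. Repeating the argument, we arrive at the contradiction $h(o) > 0$.
\end{proof}

\subsection{Construction of the threads}\label{secThreads} We first treat the case where a potential exists.

\begin{proposition}\label{threads} Let $\varphi$ be a price, and put $\omega := (8MN)^{-\varphi}$. If an $(s,\omega)$-potential exists for some $s > 0$, then there is a $\varphi$-thread. If $s > 1$, then there is a random $\varphi$-thread $T$ with
\begin{equation}\label{decay} \sum_{v \in V_{k}} \Prob\{v \in T\}^{s'} \lesssim 2^{-(s' - 1)k}, \qquad k \geq 0. \end{equation}
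In particular, its $s$-energy is finite.
\end{proposition}

\begin{proof} Let $h$ be the potential, and consider a vertex $v$ with $h(v) > 0$. Call a child $w$ of $v$ \emph{light} if $h(w) < h(v)/(4M)$. Let $\Gamma'(v)$ consist of the crossings without light members, and define $\Mod_{s}'(v,h)$ with $\Gamma'(v)$ in place of $\Gamma(v)$. Raising a minimiser for $\Mod'_{s}$ to $1$ on the light children gives
\begin{displaymath} \Mod_{s}(v,h) \leq \Mod_{s}'(v,h) + h(v)/4. \end{displaymath}
Since $h \leq \Phi h$ and $4/L \leq 1$, at least one of the following holds:
\begin{enumerate}
\item[(C)] $(4/L)^{s}\Mod_{s}'(v,h) \geq h(v)/2$.
\item[(J)] Some $w \in \ch(v)$ satisfies $\omega(\tau(w))h(w) \geq h(v)/(4M)$.
\end{enumerate}
If (C) holds, then $\Gamma'(v) \neq \emptyset$, and we take $S(v) \in \Gamma'(v)$. Otherwise we jump to a fixed child $w$ as in (J). The function $h$ is positive on $S(v)$ in both cases, so these choices define a thread $T$ with root $o$.

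Along a branch, a step into a crossing multiplies $h$ by at least $(4M)^{-1}$. A jump to $w$ multiplies it by at least $(4M)^{\varphi(\tau(w)) - 1}$. If the jumps among the first $k$ steps have total cost $P$, it follows that $h(o)(4M)^{P - k} \leq 1$. So $T$ is a $\varphi$-thread, however the crossings in $\Gamma'(v)$ were chosen.

Now let $s > 1$. We choose the sets $S(v)$ independently at random, so that the numbers $e_{v}(w) := \Prob\{w \in S(v)\}$ satisfy
\begin{equation}\label{oneStep} \sum_{w} e_{v}(w)^{s'}h(w)^{1 - s'} \leq (2Nh(v))^{1 - s'}. \end{equation}
Here and below, the sums run over vertices where $h > 0$. In case (C), we have $(4/L)^{s} \leq 1/(4N)$, and hence $\Mod_{s}'(v,h) \geq 2Nh(v)$. Lemma \ref{duality} then provides a random crossing satisfying \eqref{oneStep}. In case (J), the inequality $\varphi \geq 1$ gives $h(w) \geq 2Nh(v)$, which is \eqref{oneStep}.

Write $\pi(v) := \Prob\{v \in T\}$. The event $\{v \in T\}$ depends only on choices made in earlier generations, so $\pi(w) \leq \sum_{v} \pi(v)e_{v}(w)$. This sum has at most $N$ non-zero terms, whence
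\begin{displaymath} \pi(w)^{s'} \leq N^{s' - 1}\sum_{v} \pi(v)^{s'}e_{v}(w)^{s'}. \end{displaymath}
Together with \eqref{oneStep}, this gives
\begin{displaymath} \sum_{w \in V_{k + 1}} \pi(w)^{s'}h(w)^{1 - s'} \leq 2^{1 - s'}\sum_{v \in V_{k}} \pi(v)^{s'}h(v)^{1 - s'}. \end{displaymath}
Since $h^{1 - s'} \geq 1$, iteration proves \eqref{decay}.
\end{proof}

\subsection{Construction of the Riesz product}\label{secRiesz} From here until the end of the proof of Proposition \ref{compress}, we fix $s > 0$ and a floor $\omega$, and assume that \emph{no $(s,\omega)$-potential exists}. Put
\begin{displaymath} \theta(t) := \min\{1/2,\omega(t)^{1/s}\} \quad \text{and} \quad \theta_{1} := \theta(1) > 0. \end{displaymath}
We define integers $0 = n_{0} < n_{1} < \ldots$ and a function $\rho \colon V \to [0,1]$, beginning with $\rho(o) := 1$. Suppose that $\rho$ is known up to generation $n_{i}$. By Lemma \ref{dichotomy}, there is $n_{i + 1} > n_{i}$ with
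\begin{equation}\label{window} \sum_{v \in V_{n_{i}}} \rho(v)^{s}h_{n_{i + 1}}(v) \leq 2^{-i}. \end{equation}
For $v \in V_{k}$ with $n_{i} \leq k < n_{i + 1}$, let $\sigma_{v}$ be a minimiser for $\Mod_{s}(v,h_{n_{i + 1}})$, and define the factor
\begin{displaymath} q_{v}(w) := \max\{\theta(\tau(w)),4\sigma_{v}(w)/L\}, \qquad w \in \ch(v). \end{displaymath}
Then extend $\rho$ up to generation $n_{i + 1}$ by
\begin{equation}\label{rho} \rho(w) := \max\{\rho(v)q_{v}(w) : v \text{ is a parent of } w\}. \end{equation}
For each $w \neq o$, fix a parent $\hat{w}$ attaining the maximum. Thus $\rho(w)$ is the product of the factors along the sequence $w,\hat{w},\hat{\hat{w}},\ldots,o$. Note that
\begin{equation}\label{factors} \theta(\tau(w)) \leq q_{v}(w) \leq 1/2, \quad \text{and} \quad q_{v}(w) = \theta(\tau(w)) \text{ if } d(v,w) > 2r(v). \end{equation}
The second property gives a substitute for the doubling condition.

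\begin{lemma}\label{harnack} If $w,w' \in V_{k}$ and $d(w,w') \leq 10r_{k}$, then $\rho(w') \geq \theta_{1}\rho(w)$.
\end{lemma}

\begin{proof} We use induction on $k$. We may assume that $w \neq w'$, so $k \geq 1$ and $\tau(w) = \tau(w') = 1$. If $d(\hat{w},w) \leq 2r_{k - 1}$, then $w'$ is a child of $\hat{w}$, and $\rho(w') \geq \theta_{1}\rho(\hat{w}) \geq \theta_{1}\rho(w)$. Otherwise $\rho(w) = \theta_{1}\rho(\hat{w})$ by \eqref{factors}. The parent $v' := v_{k - 1}(w')$ of $w'$ lies within $10r_{k - 1}$ of $\hat{w}$. So the induction hypothesis gives
\begin{displaymath} \rho(w') \geq \theta_{1}\rho(v') \geq \theta_{1}^{2}\rho(\hat{w}) = \theta_{1}\rho(w). \qedhere \end{displaymath}
\end{proof}

\subsection{Construction of the metric}\label{secMetric} Set $D(x,x) := 0$. For distinct $x,y \in X$, let
\begin{displaymath} D(x,y) := \inf \sum_{i = 1}^{n} \rho(u_{i}). \end{displaymath}
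The infimum is over all sequences $u_{1},\ldots,u_{n} \in V$ such that consecutive balls $B(u_{i},2r(u_{i}))$ intersect, the first ball contains $x$, and the last contains $y$. The function $D$ is symmetric and satisfies the triangle inequality. Its positivity is proved in the next section.

\section{The relationship between $D$ and $\rho$}\label{secRelation}

We now show that $D(x,y)$ is comparable to the value of $\rho$ near $x$ at scale $d(x,y)$. Write $\rho_{k}(x) := \rho(v_{k}(x))$. For $x \neq y$, let $m(x,y) \geq 0$ be the integer $m$ with $r_{m + 1} < d(x,y) \leq r_{m}$. By \eqref{rho} and \eqref{factors},
\begin{equation}\label{lowerStep} \rho_{k + 1}(x) \geq \theta(\tau(v_{k + 1}(x)))\rho_{k}(x). \end{equation}
The balls $B_{v_{j}(x)}$ with $j \leq m(x,y)$ contain both $x$ and $y$, so $\rho_{m(x,y)}(x) > 0$.

\begin{lemma} For all $x,y \in X$,
\begin{align} \rho_{k}(x) &\lesssim 2^{j - k}\rho_{j}(x) && \text{if } 0 \leq j \leq k, \label{upperStep}\\
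\rho_{m(x,y)}(x) &\lesssim \rho_{j}(x) && \text{if } 0 < d(x,y) \leq 10r_{j}. \label{compare} \end{align}
\end{lemma}

\begin{proof} Apply the map $w \mapsto \hat{w}$ to $v_{k}(x)$ until a vertex $v \in V_{j}$ is reached. Then $\rho_{k}(x) \leq 2^{j - k}\rho(v)$ and $d(v,v_{j}(x)) \leq 6r_{j}$. So \eqref{upperStep} follows from Lemma \ref{harnack}. This also proves \eqref{compare} when $m(x,y) \geq j$. Otherwise $m(x,y) = j - 1$ and $r_{j} < d(x,y) \leq 10r_{j}$. Then $\tau(v_{j}(x)) = 1$, and \eqref{compare} follows from \eqref{lowerStep}.
\end{proof}

The main point is that small balls give no shortcuts. A \emph{$k$-path} from $x$ to $y$ is a sequence $x = u_{0},u_{1},\ldots,u_{n},u_{n + 1} = y$ with $n \geq 0$, where $u_{1},\ldots,u_{n}$ are vertices of generation at most $k$, and
\begin{displaymath} d(u_{i},u_{i + 1}) \leq 2r(u_{i}) + 2r(u_{i + 1}) + 2r_{k}, \qquad 0 \leq i \leq n. \end{displaymath}
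The endpoints are not regarded as vertices, and $r(u_{0}) = r(u_{n + 1}) := 0$. The \emph{length} of the path is $\sum_{i = 1}^{n} \rho(u_{i})$.

\begin{lemma}\label{shorten} For every $(k + 1)$-path from $x$ to $y$, there is a $k$-path from $x$ to $y$ of no greater length.
\end{lemma}

\begin{proof} Consider a maximal run of consecutive entries from $V_{k + 1}$. Its steps have size at most $6r_{k + 1}$. Cut the run into segments from left to right, starting a new segment at the first entry whose distance from the start of the current segment exceeds $r_{k}$. Delete the last segment of the run. Replace each other segment $w_{1},\ldots,w_{p}$ by the single vertex $v := v_{k}(w_{1})$. Do this for all runs.

We check that the length does not increase. A replaced segment lies in $B(v,2r_{k})$, and satisfies $d(w_{1},w_{p}) \geq r_{k} - 6r_{k + 1}$. Cut it further into pieces, ending each piece at the first entry whose distance from the start of that piece is at least $r_{k}/L$. An unfinished piece may remain at the end. The starts of successive pieces are at distance at most $r_{k}/L + 12r_{k + 1} \leq 2r_{k}/L$. If $b$ is the number of finished pieces, then
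\begin{displaymath} r_{k} - 6r_{k + 1} \leq (2b + 1)r_{k}/L, \end{displaymath}
so $b \geq L/4$. The entries of each finished piece form a crossing of $v$. By \eqref{rho} and the admissibility of $\sigma_{v}$,
\begin{displaymath} \sum_{i = 1}^{p} \rho(w_{i}) \geq \frac{4\rho(v)}{L}\sum_{i = 1}^{p} \sigma_{v}(w_{i}) \geq \rho(v). \end{displaymath}

It remains to check that the new sequence is a $k$-path. Let $u,u'$ be consecutive entries in it. Put $w := u$ if $u$ is an old entry, and otherwise let $w$ be the last entry of the segment replaced by $u$. Define $w'$ from $u'$ in the same way, using the first entry of the segment. In all cases,
\begin{displaymath} d(u,w) + 2r(w) \leq 2r(u) + 2r_{k + 1}, \end{displaymath}
and likewise for $u',w'$. In the old path, $w$ and $w'$ are either consecutive or separated by exactly one deleted segment. Hence
\begin{displaymath} d(w,w') \leq 2r(w) + 2r(w') + r_{k} + 8r_{k + 1}. \end{displaymath}
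Adding these estimates gives $d(u,u') \leq 2r(u) + 2r(u') + r_{k} + 12r_{k + 1}$. This suffices, as $12\delta \leq 1$.
\end{proof}

\begin{lemma}\label{metric} For $x \neq y$, we have $D(x,y) \sim \rho_{m(x,y)}(x)$. In particular, $D$ is a metric, and
\begin{equation}\label{diameter} \diam_{D} B(v,5r(v)) \lesssim \rho(v), \qquad v \in V, \end{equation}
where the ball is taken in the metric $d$.
\end{lemma}

\begin{proof} Write $m := m(x,y)$. The ball $B(v_{m}(x),2r_{m})$ contains $x$ and $y$, so $D(x,y) \leq \rho_{m}(x)$.

For the lower bound, let $k \geq 1$ be the least integer with $10r_{k} < d(x,y)$. Any sequence in the definition of $D(x,y)$ gives a $k'$-path for all large $k'$. By Lemma \ref{shorten} and \eqref{compare}, it suffices to show that every $k$-path from $x$ to $y$ has length $\gtrsim \rho_{j}(x)$ for some $j < k$.

We may assume that consecutive vertices of the path are distinct. Since $d(x,y) > 10r_{k}$, the path has at least one vertex, and at least two if $u_{1} \in V_{k}$. Suppose first that $u_{1}$ or $u_{2}$ is a vertex of generation less than $k$. Let $u \in V_{j}$ be the first such vertex. Then $d(x,u) \leq 2r_{j} + 8r_{k} \leq 4r_{j}$, and Lemma \ref{harnack} gives $\rho(u) \geq \theta_{1}\rho_{j}(x)$. In the remaining case, $u_{1},u_{2} \in V_{k}$ are distinct and $d(u_{1},u_{2}) \leq 6r_{k}$, so $\tau(u_{1}) = 1$. Since $d(x,u_{1}) \leq 4r_{k}$, the vertex $u_{1}$ is a child of $v_{k - 1}(x)$. Hence $\rho(u_{1}) \geq \theta_{1}\rho_{k - 1}(x)$, and the lower bound is proved.

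Finally, let $v \in V_{j}$, and let $x,y \in B(v,5r_{j})$ be distinct. Then \eqref{compare} and Lemma \ref{harnack} give $D(x,y) \lesssim \rho_{j}(x) \lesssim \rho(v)$.
\end{proof}

\section{Quasisymmetry and dimension distortion}\label{secDistortion}

\subsection{Quasisymmetry}\label{secQS} We verify that the identity map $(X,d) \to (X,D)$ is quasisymmetric. Let $y,z \neq x$, and write $t := d(x,y)/d(x,z)$, $m := m(x,y)$ and $m' := m(x,z)$. Then
\begin{equation}\label{ratio} t > \delta^{m + 1 - m'} \quad \text{and} \quad \frac{D(x,y)}{D(x,z)} \sim \frac{\rho_{m}(x)}{\rho_{m'}(x)}. \end{equation}
If $m \geq m'$, then \eqref{upperStep} bounds the last ratio by a constant times $2^{m' - m} \leq 2t^{\alpha}$, where $\delta^{\alpha} = 1/2$.

If $m < m'$, then $t > 1$ and $m' - m \leq 1 + \log_{1/\delta} t$. For $m < j \leq m'$, the ball $B_{v_{j}(x)}$ contains $x$ and $z$, so $\tau(v_{j}(x)) \geq \delta^{m' - m} \geq \delta/t$. By \eqref{lowerStep},
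\begin{displaymath} \frac{\rho_{m}(x)}{\rho_{m'}(x)} \leq \theta(\delta/t)^{-1 - \log_{1/\delta} t}. \end{displaymath}
Thus the ratio in \eqref{ratio} is bounded by a finite non-decreasing function of $t$, which tends to zero as $t \to 0$. Any such function is dominated by a homeomorphism of $[0,\infty)$, and quasisymmetry follows.

\subsection{Dimension distortion} We can now complete the upper bound.

\begin{proposition}\label{compress} Let $s > 0$. If there is no $(s,\omega)$-potential for some $\delta$, some choice of nets and some floor $\omega$, then $\Cd X \leq s$.
\end{proposition}

\begin{proof} By Section \ref{secQS}, it suffices to show that $\calH^{s}(X,D) = 0$. Fix $i$, and write $g := h_{n_{i + 1}}$. Let $v$ be a vertex of generation at least $n_{i}$ with $g(v) < 1$. Its generation is then less than $n_{i + 1}$, and $g(v) = \Phi g(v)$ by \eqref{recursion}. Since $q_{v}(w)^{s} \leq (4/L)^{s}\sigma_{v}(w)^{s} + \omega(\tau(w))$, we obtain
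\begin{equation}\label{super} \sum_{w : \hat{w} = v} \rho(w)^{s}g(w) \leq \rho(v)^{s}\sum_{w \in \ch(v)} q_{v}(w)^{s}g(w) \leq \rho(v)^{s}g(v). \end{equation}
Starting from $V_{n_{i}}$, repeatedly replace every vertex $v$ with $g(v) < 1$ by the set $\{w : \hat{w} = v\}$. The process stops by generation $n_{i + 1}$, and leaves a set $W$ on which $g = 1$. By \eqref{window} and \eqref{super},
\begin{displaymath} \sum_{v \in W} \rho(v)^{s} \leq 2^{-i}. \end{displaymath}
Every vertex of $V_{n_{i + 1}}$ belongs to $W$ or descends from a member of $W$. So the balls $B(v,5r(v))$, $v \in W$, cover $X$. Apply \eqref{diameter}, and let $i \to \infty$.
\end{proof}

We turn to the lower bound. For use in Corollary \ref{subset}, we consider maps defined on a subset of $X$. Let $Z \subset X$ be compact, let $f$ be an $\eta$-quasisymmetric map on $Z$, and write
\begin{displaymath} \Delta(v) := \diam f(B_{v} \cap Z). \end{displaymath}
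We say that $Z$ \emph{carries} a thread $T$ if $v \in Z$ and $\diam (B_{v} \cap Z) = \diam B_{v}$ for all $v \in T$. Of course, $X$ carries every thread. By \cite[Proposition 10.8]{He}, any sets $A \subset B \subset Z$ of positive diameter satisfy
\begin{equation}\label{qsDiam} \frac{1}{2\eta(\diam B/\diam A)} \leq \frac{\diam f(A)}{\diam f(B)} \leq \eta\left(\frac{2\diam A}{\diam B}\right). \end{equation}

\begin{lemma}\label{cover} Assume that $a > 0$ and $\calH^{a}(f(Z)) = 0$. Then there are sets $W_{j} \subset \bigcup_{k \geq j} V_{k}$ with $\sum_{v \in W_{j}} \Delta(v)^{a} \to 0$, and with the following property. If $Z$ carries $T$, and the root of $T$ has generation at most $j$, then $W_{j}$ meets every branch of $T$.
\end{lemma}

\begin{proof} Since $f^{-1}$ is uniformly continuous, we can cover $Z$ by non-empty sets $U_{1},U_{2},\ldots \subset Z$ with $\diam U_{i} \leq r_{j}$ and $\sum_{i} (\diam f(U_{i}))^{a} \leq 1/j$. For each $i$, we choose $k \geq j$ and put into $W_{j}$ all $v \in V_{k}$ with $\dist(v,U_{i}) \leq 4r_{k}$.

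If $\diam U_{i} > 0$, choose $k$ so that $r_{k + 1} < \diam U_{i} \leq r_{k}$. Then \eqref{qsDiam} gives $\Delta(v) \leq 2\eta(40/\delta)\diam f(U_{i})$ for these vertices. If $U_{i}$ is a point, choose $k$ so large that $\Delta(v)^{a} \leq 2^{-i}/j$ for these vertices. Each $i$ contributes at most $N$ vertices, so $\sum_{W_{j}} \Delta(v)^{a} \lesssim 1/j$. A branch of $T$ converges to a point of some $U_{i}$, and its vertex of generation $k$ lies within $4r_{k}$ of that point. Hence the branch meets $W_{j}$.
\end{proof}

\begin{lemma}\label{long} Let $0 < t < 1$. If $\delta$ is small enough, depending only on $\eta,t,N$, then there is a price $\varphi$ with the following property. For every $\varphi$-thread $T$ carried by $Z$, there is $c_{T} > 0$ such that
\begin{displaymath} \sum_{v \in W \cap T} \Delta(v)^{t} \geq c_{T} \end{displaymath}
whenever $W \subset V$ meets every branch of $T$.
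\end{lemma}

\begin{proof} Choose $\delta$ so small that $\eta(80L\delta)^{t - 1} \geq 4N\eta(40L)$, and define
\begin{displaymath} \varphi(\xi) := \max\big\{1,\log_{2}\big(2N[2\eta(40/(\delta \xi))]^{t}\big)\big\}, \qquad 0 < \xi \leq 1. \end{displaymath}
Let $T$ be a $\varphi$-thread carried by $Z$. All its jumps have finite cost, so $\tau$ and $\Delta$ are positive on $T$.

If $S(v) = \gamma$ is a crossing, then the triangle inequality and \eqref{qsDiam} give
\begin{displaymath} \sum_{w \in \gamma} \Delta(w) \geq \diam f(\gamma) \geq \frac{\Delta(v)}{2\eta(40L)} \quad \text{and} \quad \max_{w \in \gamma} \Delta(w) \leq \eta(80L\delta)\Delta(v). \end{displaymath}
By the choice of $\delta$,
\begin{equation}\label{crossGain} \sum_{w \in \gamma} \Delta(w)^{t} \geq 2N\Delta(v)^{t}. \end{equation}
If $S(v) = \{w\}$, then $\diam(B_{w} \cap Z) \geq \tau(w)\delta r(v)$. So \eqref{qsDiam} and the choice of $\varphi$ give
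\begin{equation}\label{jumpLoss} 2^{\varphi(\tau(w))}\Delta(w)^{t} \geq 2N\Delta(v)^{t}. \end{equation}

Choose a random branch by moving from $v$ to $w \in S(v)$ with probability proportional to $\Delta(w)^{t}$. By \eqref{crossGain}, \eqref{jumpLoss} and the definition of a $\varphi$-thread, the branch begins with a given sequence $v_{0},\ldots,v_{k}$ with probability at most
\begin{displaymath} (2N)^{-k}\,2^{k + C}\,\Delta(v_{k})^{t}/\Delta(v_{0})^{t}. \end{displaymath}
At most $N^{k}$ such sequences end at a given vertex. So the branch visits $v \in T$ with probability at most $2^{C}\Delta(v)^{t}/\Delta(v_{0})^{t}$. It visits $W \cap T$ with probability one, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGeneral}] Suppose that $0 < s < \Cd X$. By Proposition \ref{compress}, there is an $(s,\omega)$-potential for every $\delta$ and every floor $\omega$. Proposition \ref{threads} then gives a $\varphi$-thread for every $\delta$ and $\varphi$. If $s > 1$, it gives a random $\varphi$-thread of finite $s$-energy. This proves the second assertion in (i), and the ``only if'' part of (ii).

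For the converses, let $f$ be a quasisymmetric map on $Z := X$, and let $0 < t < 1$. Take $\delta$ and $\varphi$ from Lemma \ref{long}. If a $\varphi$-thread exists, then Lemmas \ref{cover} and \ref{long} show that $\calH^{t}(f(X)) > 0$. Letting $t \to 1$ completes the proof of (i).

Finally, assume that $T$ is a random $\varphi$-thread of finite $s$-energy. If $\calH^{st}(f(X)) = 0$, take the sets $W_{j}$ from Lemma \ref{cover} with $a = st$. By H\"older's inequality,
\begin{displaymath} \E \sum_{v \in W_{j} \cap T} \Delta(v)^{t} \leq \Big(\sum_{v \in W_{j}} \Delta(v)^{st}\Big)^{1/s}\Big(\sum_{v \in V} \Prob\{v \in T\}^{s'}\Big)^{1/s'} \to 0. \end{displaymath}
By Fatou's lemma, the random sum on the left almost surely has lower limit zero. This contradicts Lemma \ref{long}. Hence $\Hd f(X) \geq st$. Letting $t \to 1$ gives $\Cd X \geq s$, and letting $s \to Q$ completes the proof of (ii).
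\end{proof}

\section{Products, subsets and the line}\label{secConsequences}

\subsection{Products} Potentials can be multiplied, like Frostman measures.

\begin{proof}[Proof of Corollary \ref{product}] Give $X \times Y$ the maximum metric. It contains isometric copies of both factors, so we may assume that $\Cd X$ and $\Cd Y$ are positive. They are then at least one. Fix $0 < s_{1} < \Cd X$ and $0 < s_{2} < \Cd Y$ with $s := s_{1} + s_{2} > 1$.

Use a common constant $N$ for the three spaces. For any $\delta$, use in $X \times Y$ the products of the nets of $X$ and $Y$. Then
\begin{displaymath} \ch(v_{1},v_{2}) = \ch(v_{1}) \times \ch(v_{2}) \quad \text{and} \quad \tau(w_{1},w_{2}) = \max\{\tau(w_{1}),\tau(w_{2})\}. \end{displaymath}
Given a floor $\omega$, Proposition \ref{compress} supplies an $(s_{1},\omega/3)$-potential $g_{1}$ on $X$ and an $(s_{2},\omega/3)$-potential $g_{2}$ on $Y$. We claim that $g(v_{1},v_{2}) := g_{1}(v_{1})g_{2}(v_{2})$ is an $(s,\omega)$-potential.

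Fix $v = (v_{1},v_{2})$ of generation $k$. Let $G_{i}$ be the sum of $g_{i}$ over the children of $v_{i}$ that lie in $B(v_{i},2r_{k})$. The product of a crossing of $v_{1}$ with any such child of $v_{2}$ is a crossing of $v$, and the same holds with the indices exchanged. Hence
\begin{displaymath} \Mod_{s}(v,g) \geq \max\{G_{2}\Mod_{s}(v_{1},g_{1}),\, G_{1}\Mod_{s}(v_{2},g_{2})\}. \end{displaymath}
H\"older's inequality gives $\Mod_{s_{i}}(v_{i},g_{i}) \leq G_{i}^{1 - s_{i}/s}\Mod_{s}(v_{i},g_{i})^{s_{i}/s}$. Consequently,
\begin{displaymath} \Mod_{s_{1}}(v_{1},g_{1})\Mod_{s_{2}}(v_{2},g_{2}) \leq \Mod_{s}(v,g). \end{displaymath}
Now multiply the two inequalities $g_{i}(v_{i}) \leq \Phi g_{i}(v_{i})$. The product of the modulus terms is at most $(4/L)^{s}\Mod_{s}(v,g)$. Each of the two terms in $\Phi g_{i}(v_{i})$ is at most $\sum_{\ch(v_{i})} g_{i}$. So each of the other three products is at most $\frac{1}{3}\sum_{w \in \ch(v)} \omega(\tau(w))g(w)$. This proves the claim.

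By Proposition \ref{threads}, the space $X \times Y$ has random $\varphi$-threads of finite $s$-energy for all $\delta$ and $\varphi$. The last paragraph of the proof of Theorem \ref{mainGeneral} gives $\Cd (X \times Y) \geq s_{1} + s_{2}$.
\end{proof}

\subsection{Subsets} Write $|T|$ for the set of limits of the branches of a thread $T$.

\begin{proof}[Proof of Corollary \ref{subset}] Let $Q := \Hd X = \Cd X$. We first find, for any $\delta$ and $\varphi$, a $\varphi$-thread with $\calH^{1}(|T|) = 0$. Define $\kappa > 0$ by $\delta^{2\kappa} = 1/2$, and choose $1 < s < Q$ with $s + \kappa > Q$. Propositions \ref{compress} and \ref{threads} give a random $\varphi$-thread satisfying \eqref{decay}. Apply Lemma \ref{cover} to the identity map of $X$, with $a = s + \kappa$. Here $\Delta(v) \sim r(v)$ by uniform perfectness, so
\begin{displaymath} \E \sum_{v \in W_{j} \cap T} r(v) \leq \Big(\sum_{v \in W_{j}} r(v)^{s + \kappa}\Big)^{1/s}\Big(\sum_{v \in V} \Prob\{v \in T\}^{s'}r(v)^{-\kappa(s' - 1)}\Big)^{1/s'}. \end{displaymath}
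The second factor is finite by \eqref{decay}, and the first tends to zero. The balls $B_{v}$, $v \in W_{j} \cap T$, cover $|T|$. Hence $\calH^{1}(|T|) = 0$ almost surely.

Fix such a thread. Passing to the part of $T$ below one of its vertices, we may assume that the root has arbitrarily large generation. Form a set $Z(T)$ by adding to $|T|$ all the vertices $v \in T$ and, for each of them, two points of $B_{v}$ at distance $\diam B_{v}$. By K\"onig's lemma, $|T|$ is closed and contains all accumulation points of the added points. So $Z(T)$ is compact, carries $T$, and has zero length. It lies in the ball $B_{v_{0}}$ of the root.

For integers $i \geq 100L$ and $j \geq 1$, let $Z_{ij}$ be such a set for $\delta = 1/i$ and the constant price $j$, with $\diam Z_{ij} \leq 1/j$. For each $i$, keep infinitely many $j$, so that the sets $Z_{ij}$ converge to a point $z_{i}$ and stay in $B(z_{i},1/i)$. Then keep infinitely many $i$, so that $z_{i} \to z$. Let $F$ be the union of $z$ and the remaining points $z_{i}$ and sets $Z_{ij}$. This set is compact, and $\calH^{1}(F) = 0$.

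Let $f$ be quasisymmetric on $F$, and let $0 < t < 1$. Choose a remaining $i$ so large that Lemma \ref{long} applies with $\delta = 1/i$, and let $\varphi$ be the resulting price. Since $\tau$ is bounded from below, the thread carried by $Z_{ij}$ is a $\varphi$-thread for large $j$. Lemmas \ref{cover} and \ref{long}, with $Z = F$, give $\Hd f(F) \geq t$. Hence $1 \leq \Cd F \leq \Hd F \leq 1$.
\end{proof}

\subsection{The line} Here the recursion \eqref{recursion} is replaced by a game, in which one player positions the peaks of the Riesz product. We use Martin's theorem \cite{Ma}: in an infinite two-player game of perfect information, with finitely many possible moves and a Borel winning condition, one of the players has a winning strategy.

\begin{proof}[Proof of Theorem \ref{line}] Clearly (a) implies (b).

Assume (b). Fix an integer $\ell \geq 4$, and put $b := 2^{\ell}$. In round $k$ of the game, Player I suggests a digit in $\{1,\ldots,b - 2\}$. Player II then chooses any digit $x_{k} \in \{0,\ldots,b - 1\}$. Let $R_{k}$ be the number of times, in the first $k$ rounds, that II rejects the suggestion by choosing a different digit. Player II wins if
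\begin{displaymath} \sum_{k \geq 1} x_{k}b^{-k} \in E \quad \text{and} \quad \limsup_{k \to \infty} R_{k}/k \leq 1/\ell. \end{displaymath}
This condition is Borel.

Suppose that I has a winning strategy. It selects one child of every $b$-adic subinterval of $[0,1]$, and this child is never the first or the last. For $0 < \theta < 1/b$, define a probability measure $\nu$ by giving the selected child the share $1 - (b - 1)\theta$ of its parent's mass, and every other child the share $\theta$. Extend $\nu$ periodically to $\R$. The products giving the masses of two adjacent $b$-adic intervals of equal length differ in at most one factor, because first and last children always receive $\theta$. So $\nu$ is doubling, and its primitive $f$ is a quasisymmetric homeomorphism of $\R$.

Every $x \in E$ has $R_{k} > k/\ell$ for infinitely many $k$, when II plays the digits of $x$. For these $k$, the point $x$ lies in a closed $b$-adic interval $I$ of generation $k$ with $|f(I)| \leq \theta^{k/\ell}$. There are only $b^{k}$ intervals of generation $k$, so
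\begin{displaymath} \Hd f(E) \leq \frac{\ell \log b}{\log(1/\theta)}. \end{displaymath}
As $\theta \to 0$, this contradicts (b). Hence II has a winning strategy.

Use this strategy to build a tree of positions. At a given position, if II accepts each of the $b - 2$ possible suggestions, keep all $b - 2$ continuations. Otherwise choose one suggestion that II rejects, and keep only that continuation. The positions in the tree are determined by the digits of II, so we may regard it as a tree of $b$-adic intervals. Every infinite branch is a play won by II, and $R_{k}$ counts the vertices with only one child among its first $k$ vertices.

The compact space of branches is the union, over $C \in \N$, of the closed sets
\begin{displaymath} \{R_{k} \leq 2k/\ell + C \text{ for all } k\}. \end{displaymath}
By Baire's theorem, one of these sets contains all the branches through some vertex. Discard the other branches. After increasing $C$, every remaining branch has at most $2k/\ell + C$ vertices with one child among its first $k$ vertices.

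Now view the tree as a tree of dyadic intervals. A $b$-adic step with $b - 2$ children contributes at most one dyadic interval with a single child to any branch. A $b$-adic step with one child contributes $\ell$ of them. So at most $3k + \ell C$ of the first $k\ell$ dyadic intervals on a branch have a single child. Let $\mu$ divide the mass of each interval equally among its children in the tree. Then $\mu$ is fair, $\spt \mu \subset E$, and $\mu(I) \lesssim |I|^{1 - 3/\ell}$. Letting $\ell \to \infty$ proves (c).

Finally, assume (c), and let $f \colon \R \to \R$ be quasisymmetric. There is $0 < c < 1/2$ such that
\begin{displaymath} c|f(I)| \leq |f(I')| \leq (1 - c)|f(I)| \end{displaymath}
whenever $I'$ is a half of an interval $I$. Let $\mu$ be as in (c), and consider the tree of dyadic intervals of positive $\mu$-measure. If such an interval $I$ has generation $k$, and $n$ of its ancestors have a single child, then $\mu(I) = 2^{n - k}$. So $n \leq (1 - t)k + \log_{2} C$.

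Define a probability measure $\mu'$ on the branches of this tree by dividing the mass of each interval among its children $I'$ in proportion to $|f(I')|$. The branches through $I$ have total mass
\begin{displaymath} \lesssim c^{-n}|f(I)| \lesssim |f(I)|^{1 - \beta(1 - t)}, \qquad \beta := \frac{\log c}{\log(1 - c)}, \end{displaymath}
where we used $|f(I)| \lesssim (1 - c)^{k}$. All branches converge to points of $\spt \mu \subset E$. Any interval $J \subset [0,1]$ meets at most three closed dyadic intervals with length in $[|J|,2|J|)$, and their images have length $\sim |f(J)|$. The mass distribution principle, applied to the image of $\mu'$ on $f(E)$, gives $\Hd f(E) \geq 1 - \beta(1 - t)$. Letting $t \to 1$ proves (a).
\end{proof}

\appendix

\section{A lemma on modulus and random sets}\label{A}

The following form of duality was used in Proposition \ref{threads}, with $\Gamma = \Gamma'(v)$ and $U$ the union of its members.

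\begin{lemma}\label{duality} Let $\Gamma$ be a non-empty family of non-empty subsets of a finite set $U$. Let $h \colon U \to (0,\infty)$ and $s > 1$. Denote by $m$ the minimum of $\sum_{w} \sigma(w)^{s}h(w)$ over all $\sigma \colon U \to [0,1]$ whose sum over each member of $\Gamma$ is at least one. Then there is a random $\gamma \in \Gamma$ such that $e(w) := \Prob\{w \in \gamma\}$ satisfies
\begin{displaymath} \sum_{w \in U} e(w)^{s'}h(w)^{1 - s'} \leq m^{1 - s'}. \end{displaymath}
\end{lemma}

\begin{proof} Choose the distribution of $\gamma$ to minimise the left hand side, and call the minimum $J > 0$. For $\gamma_{0} \in \Gamma$, replace $e$ by $(1 - \lambda)e + \lambda \mathbf{1}_{\gamma_{0}}$ and differentiate at $\lambda = 0$. This gives
\begin{displaymath} \sum_{w \in \gamma_{0}} (e(w)/h(w))^{s' - 1} \geq J. \end{displaymath}
So $\sigma := \min\{1,(e/h)^{s' - 1}/J\}$ competes in the definition of $m$. Since $s(s' - 1) = s'$, we obtain $m \leq J^{1 - s}$. This is equivalent to $J \leq m^{1 - s'}$.
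\end{proof}

\end{document}
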